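\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\zz}{{\mathfrak z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[TBG in a random magnetic field]{Spectral theory of twisted bilayer graphene in a random magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
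We determine the low-energy density of states of chiral twisted bilayer graphene in a Gaussian random magnetic field, for every twisting angle, mean flux and disorder strength. Single-layer graphene is a special case. For short-range vector potentials at the critical flux we prove the power law predicted by Ludwig, Fisher, Shankar and Grinstein, together with the predicted freezing transition of its exponent. For short-range magnetic fields we find a Dyson singularity: the integrated density of states of each Dirac cone is asymptotic to $g/(8\pi^2|\log E|)$, where $g$ is the disorder strength. The constant comes from Parisi--Sourlas dimensional reduction. Away from the critical flux we obtain the sharp logarithmic asymptotics of the spectral tails. For short-range fields their exponent measures the multiplicity of the magic angle.
\end{abstract}

\maketitle

\section{Introduction}

Twisted bilayer graphene (TBG) has very narrow bands at a discrete set of twisting angles \cite{BM11}. In the chiral limit of the Bistritzer--MacDonald model these bands are exactly flat \cite{TKV19,BEWZ22}. With a magnetic potential $A$, the chiral Hamiltonian on $L^2(\CC;\CC^4)$ is
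\begin{equation}\label{eq:H}
H=\begin{pmatrix}0&D^*\\ D&0\end{pmatrix},\qquad
D=\begin{pmatrix}a&\alpha_1U(z)\\ \alpha_1U(-z)&a\end{pmatrix},\qquad a=2D_{\bar z}-A(z).
\end{equation}
Here $U$ is the tunnelling potential and $\alpha_1\in\RR$ is proportional to the inverse twisting angle. For $\alpha_1=0$ we get two copies of the Dirac operator of graphene.

Becker and Zhu \cite{BZ24}, following Sheffer and Stern \cite{SS21}, analysed \eqref{eq:H} for constant, periodic and compactly supported fields. At a magic angle of multiplicity $m\in\{1,2\}$ and rational flux $\Phi$ per moir\'e cell, they found the flat band isolated except when $\Phi=2\pi m$. At this \emph{critical flux} other bands touch it. For non-magic angles, where we set $m=0$, the critical flux is $0$.

Real samples carry random fields; ripples, for instance, act as random vector potentials \cite{GHL08}. Bloch--Floquet theory then no longer applies and the gaps fill with spectrum. We ask how many states lie near zero energy. Let $N(E)$ be the number of states per unit area in $(0,E]$, so that the flat band itself is not counted, and let
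\[
b=\big||\Phi|-2\pi m\big|\big/|\CC/\Gamma|
\]
be the distance of the mean field from its critical value. We treat the two standard types of Gaussian disorder of strength $g$: (A) a vector potential with short-range correlations, and (B) a magnetic field with short-range correlations. As $E\downarrow0$, the answer is as follows.
\[
\renewcommand{\arraystretch}{2}
\begin{array}{c|c|c}
N(E)& b=0& b>0\\ \hline
\text{(A)}& E^{2/\zz+o(1)}& \exp\Big(-(1+o(1))\dfrac{2\pi}{g}\dfrac{\log^2E}{\log|\log E|}\Big)\\ \hline
\text{(B)}& (1+o(1))\dfrac{\mathfrak m\,g}{8\pi^2|\log E|}& E^{4\pi b/g+o(1)}
\end{array}
\]
Here $\mathfrak m=2$ at non-magic angles, $\mathfrak m=1$ at magic angles, and
\begin{equation}\label{eq:z}
\zz=1+\frac g\pi\quad (g\le2\pi),\qquad \zz=4\sqrt{\frac g{2\pi}}-1\quad(g\ge2\pi).
\end{equation}

For graphene, the first exponent in \eqref{eq:z} was predicted by Ludwig, Fisher, Shankar and Grinstein \cite{LFSG94}. Freezing of the zero mode at $g=2\pi$ was found in \cite{CMW96}, and the second exponent was predicted in \cite{MDH02,HL02,MRF03}. These works use replicas, renormalisation or variational heuristics, and we know of no earlier proof of either exponent. A related transition is rigorous for the random walk driven by the Gaussian free field \cite{BDG20}.

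For disorder of type (B), Casher and Neuberger \cite{CN84} argued that the density of states diverges at zero. Ueki \cite{Ue04} proved an index formula for random Pauli operators and lower bounds on $N$ in special cases. Our formula is a two-dimensional counterpart of Dyson's singularity \cite{Dy53}. We have not seen its constant, or the two laws for $b>0$, in the literature. Random tunnelling potentials in TBG are studied in \cite{BOV24}; we do not treat them, nor the non-chiral model.

Several ideas are borrowed. The description of magic angles by bundles over an elliptic curve appears in \cite{PM21}. Hitrik, Sj\"ostrand and Vogel \cite{HSV25} count exponentially small singular values of $\bar\partial$, for smooth deterministic weights, by a double obstacle problem. We observe that, with white noise as its source, this problem is solved in law by the dimensional reduction of Parisi and Sourlas \cite{PS79}, which was made rigorous in \cite{KLP84,ADG20}.

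The rest of the article is organised as follows.
\begin{itemize}
\item Section \ref{s:model} defines the random Hamiltonian and $N(E)$.
\item Section \ref{s:red} reduces the problem to two scalar Dirac operators.
\item Section \ref{s:off} treats $b>0$ in Theorem \ref{t:off}.
\item Section \ref{s:A} proves the power law and the freezing transition in Theorem \ref{t:A}.
\item Section \ref{s:B} proves the Dyson singularity, and the crossover to $b>0$, in Theorem \ref{t:B}.
\end{itemize}

\section{The chiral model in a random magnetic field}\label{s:model}

\noindent\textbf{Notation.} We write $\DD_R=\{|z|<R\}$ and $\osc w=\sup w-\inf w$. We fix a radial probability density $\theta\in C_c^\infty(\DD_1)$ and put $\theta_r=r^{-2}\theta(\cdot/r)$. For a stationary field $f$, $\|f\|_{p}$ is the $L^p(\PP)$ norm of $f(0)$. Differential operators have their maximal domains; for the first order operators below, $C_c^\infty$ is a core.

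\subsection{Moir\'e lattice and magic angles}
As in \cite{BZ24}, let $\omega=e^{2\pi i/3}$, $\zeta_j=\frac{4\pi i}3\omega^j$, $\Gamma=\zeta_1\ZZ\oplus\zeta_2\ZZ$, and
\[
U(z)=\sum_{\ell=0}^2\omega^\ell\exp\big(\tfrac12(z\bar\omega^\ell-\bar z\omega^\ell)\big).
\]
Let $D_0$ be the operator $D$ for $A=0$. It commutes with the translations
\[
\mathscr L_{\mathbf n}u=\diag(\omega^{n_1+n_2},1)\,u(\cdot+n_1\zeta_1+n_2\zeta_2).
\]
The \emph{multiplicity} of $\alpha_1$ is $m=\min_{\mathbf k\in\CC}\dim\ker(D_0+\mathbf k)$, the kernel being taken in $\mathscr L$-invariant functions. The angle is magic exactly when $m\ge1$. For every $\alpha_1$, this kernel is non-trivial at two values of $\mathbf k$ that are distinct modulo $\Gamma^*$. These are the protected states of \cite{BEWZ22}.

\subsection{Random magnetic fields}
\beg{assumption}
The magnetic field is $B=\Phi/|\CC/\Gamma|+\beta$, where $\Phi\in\RR$ and $\beta$ is a centred stationary Gaussian field with
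\[
\EE\,\beta(z)\beta(z')=(2\pi)^{-2}\int e^{i\langle k,z-z'\rangle}S(k)\,dk .
\]
For an even Schwartz function $s\ge0$ with $g:=s(0)>0$, one of the following holds:
\[
\textup{(A)}\quad S(k)=|k|^2s(k),\qquad\qquad\textup{(B)}\quad S(k)=s(k).
\]
\end{assumption}
In case (A), $\beta$ is the curl of a vector potential whose two components are independent and have spectral density $s$. In both cases we realise $\beta=\sqrt{S(D)}\,\xi$ with $\xi$ a white noise.

Given a smooth field $B$, choose $\Psi$ with $\Delta\Psi=B$ and set $A=2i\partial_{\bar z}\Psi$. Then
\begin{equation}\label{eq:a}
a=e^{-\Psi}(2D_{\bar z})e^{\Psi},\qquad [a,a^*]=2B,\qquad a^*a=(D_x-A)^2-B.
\end{equation}
Adding a harmonic function to $\Psi$ conjugates $a$ by a unimodular function. This gauge freedom is also available on any disc.

\subsection{Density of states}
Call a random operator \emph{covariant} if translation by $\Gamma$, followed by a diagonal unimodular multiplier, carries it to the operator of the translated realisation. For covariant $P\ge0$, let
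\[
\mathcal T(P)=|\CC/\Gamma|^{-1}\,\EE\tr(\one_{\mathcal C}P\one_{\mathcal C}),
\]
where $\mathcal C$ is a cell of $\Gamma$. Decomposing into cells gives $\mathcal T(TT^*)=\mathcal T(T^*T)$, also when $T$ intertwines two different families of multipliers. We define
\[
N(E):=\mathcal T\one_{(0,E]}(H)=\mathcal T\one_{(0,E]}(|D|).
\]

\section{Reduction to scalar Dirac operators}\label{s:red}

For a closed covariant operator $T$, put $\nu(T,E)=\mathcal T\one_{[0,E]}(|T|)$.

\begin{lemm}\label{l:sim}
If $M$ is covariant and $\|M\|\|M^{-1}\|\le C$, then
\[
\nu(T,E)\le\nu(M^{-1}TM,CE).
\]
\end{lemm}
\begin{proof}
Let $T'=M^{-1}TM$. The range of $M^{-1}\one_{[0,E]}(|T|)$ is closed. By polar decomposition, the projection onto it has trace $\nu(T,E)$. On this range $\|T'v\|\le CE\|v\|$, so $\one_{[0,CE]}(|T'|)$ is injective there. A second polar decomposition gives the claim.
\end{proof}

\begin{lemm}\label{l:dens}
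Let $B$ be a smooth stationary field. Put $\Pi=\one_{[0,E]}(|a|)$, $\varrho(z)=\Pi(z,z)$ and $\nu=\nu(a,E)=\EE\varrho(0)$.
\begin{enumerate}
\item For bounded real $\chi$, $\EE\|\chi\Pi\|_\HS^2=\nu\int\chi^2$ and $\EE\|\chi a\Pi\|_\HS^2\le E^2\nu\int\chi^2$.
\item $\varrho(0)\le C(1+E+\|B\|_{L^\infty(\DD_1)})^C$. So $\varrho(0)$ has all moments if $B$ is Gaussian.
\item If $\nu<\infty$, then $\|\varrho\|_2\le C(E^2+\|B\|_2)$.
\item Suppose $\|au\|\le\delta E\|u\|$ on a space of random dimension $d$ of functions supported in $\DD_R$. Then $\pi R^2\nu\ge(1-\delta^2)\EE d$.
\end{enumerate}
\end{lemm}
\begin{proof}
Part (1) follows from stationarity and $\mathcal T(a\Pi a^*)=\mathcal T(\Pi a^*a\Pi)$.

For (2), $\varrho(0)$ is the supremum of $|u(0)|^2$ over unit vectors in the range of $\Pi$, and these satisfy $\|a^*au\|\le E^2$. Apply the interior $H^2$ estimate in the gauge where $\Psi=0$ on $\partial\DD_1$.

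For (3), the magnetic Lieb--Thirring inequality \cite[Ch.~4]{LS10} states that $\tr((D_x-A)^2P)\ge K\int P(z,z)^2$ for $0\le P\le1$, with a universal $K>0$. For $P=\chi\Pi\chi$ and $0\le\chi\le1$, \eqref{eq:a} gives
\[
K\int\chi^4\varrho^2\le\|a\chi\Pi\|^2_\HS+\int B\chi^2\varrho .
\]
Use Young's inequality, take expectations and dilate $\chi$. By (1) we get $\EE\varrho^2\le C(E^2\EE\varrho+\EE B^2)$.

For (4), each vector of an orthonormal basis satisfies $\|\Pi u\|^2\ge1-\delta^2$. Sum, and use (1).
\end{proof}

For $b\ge0$, let $\nu_b(E)=\nu(a,E)$ for the field $B=-b+\beta$, and let $n_b(E)=\nu_b(E)-\nu_b(0)$. Set $b_+=(|\Phi|+2\pi m)/|\CC/\Gamma|$.

\begin{prop}\label{p:red}
There is $C$, depending only on $\alpha_1$, such that
\[
n_b(E/C)+n_{b_+}(E/C)\le N(E)\le n_b(CE)+n_{b_+}(CE).
\]
\end{prop}
\begin{proof}
The operator $D_0$ and the translations $\mathscr L_{\mathbf n}$ define a holomorphic bundle of rank two and degree zero over $\CC/\Gamma$. The operators $D_0+\mathbf k$ give its twists by all line bundles of degree zero.

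By Atiyah's classification \cite{At57}, the bundle is either a sum of line bundles of degrees $\pm d$, or a non-split extension of a line bundle of degree zero by itself. In the second case only one twist has a section, which the protected states rule out. In the first case a generic twist has exactly $d$ sections, so $d=m$.

Every line bundle of degree $\pm m$ is given by the operator $a+\mathbf k$ for the constant field $\pm b_m$, where $b_m=2\pi m/|\CC/\Gamma|$. The constant $\mathbf k$ can be gauged away. The isomorphism of bundles is therefore a smooth covariant matrix function $M$ that conjugates $D_0$ to the sum of these two scalar operators. Since the torus is compact, $M$ and $M^{-1}$ are bounded. The scalar $A$ commutes with $M$, so
\[
M^{-1}DM=\diag(a_{B+b_m},a_{B-b_m}),
\]
where the subscript indicates the field. Apply Lemma \ref{l:sim} in both directions and subtract the traces of the two kernels, which are equal and finite.

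Finally, $\mathcal T\one_{(0,E]}(|a|)=\mathcal T\one_{(0,E]}(|a^*|)$. Complex conjugation carries $a^*$ for $\Psi$ to $-a$ for $-\Psi$, and $\beta$ has the law of $-\beta$. So this trace depends only on the modulus of the mean field.
\end{proof}

Each upper bound below shows that $\nu_b(E)\to0$ as $E\to0$. Hence $n_b=\nu_b$, and it suffices to study $\nu_b$. We take $B=-b+\beta$ from now on.

\section{Away from the critical flux}\label{s:off}

\begin{theo}[Spectral tails]\label{t:off}
Let $b>0$. Then $\log N(e^{-t})\sim-I(t)$ as $t\to\infty$, where
\[
I(t)=\frac{2\pi t^2}{g\log t}\ \text{ in case \textup{(A)}},\qquad I(t)=\frac{4\pi b\,t}{g}\ \text{ in case \textup{(B)}}.
\]
\end{theo}

In case (B), at a magic angle and zero mean flux, this reads
\[
N(E)=E^{8\pi^2m/(g|\CC/\Gamma|)+o(1)}.
\]
So a random field alone distinguishes magic angles of different multiplicities.

Let $\mathscr G_T$ be the set of Green functions $G=G_\Omega(z_0,\cdot)$ of smooth open sets $\Omega\subset\DD_R$, extended by zero, with $\int G\le T$. Then $-\Delta G=\delta_{z_0}-\varpi$ for a probability measure $\varpi$. In particular $|\widehat G(k)|\le2|k|^{-2}$.

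\begin{lemm}\label{l:green}
Let $\sigma^2(T)=\frac g{4\pi}\log T$ in case \textup{(A)} and $\sigma^2(T)=\frac g{2\pi}T$ in case \textup{(B)}. For $R\ge2$, $1\le T\le R^2$ and $\varepsilon>0$,
\[
\sup_{G\in\mathscr G_T}\Var\int G\beta\le(1+\varepsilon)\sigma^2(T)+C_\varepsilon,\qquad
\EE\sup_{G\in\mathscr G_T}\int G\beta\le C\sqrt{T\log R}.
\]
If $G$ is the Green function of a disc with pole at its centre and $\int G=T$, then $\Var\int G\beta\sim\sigma^2(T)$ as $T\to\infty$.
\end{lemm}
\begin{proof}
Let $\mu(\tau)=|\{G>\tau\}|$. For regular values $\tau$ we have $\int_{G=\tau}|\nabla G|=1$. The coarea formula, Cauchy--Schwarz and the isoperimetric inequality then give $-\mu'\ge4\pi\mu$. Integrating twice,
\begin{equation}\label{eq:iso}
\int(G-\tau)_+\le Te^{-4\pi\tau},\qquad\text{and hence}\qquad\int G^2\le\frac T{2\pi}.
\end{equation}
Frequencies $|k|\ge k_0$ contribute $\mathcal O_{k_0}(1)$ to the variance. This proves the first bound in case (B).

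In case (A), choose $k_0$ and a Gaussian probability density $p$ with $s\le(1+\varepsilon)g\widehat p$ on $|k|\le k_0$. The low frequencies contribute at most $(1+\varepsilon)g$ times
\[
\int(G*p)(-\Delta G)\le(G*p)(z_0)\le\frac{\log T}{4\pi}+\|p\|_{L^\infty}.
\]
The last step is \eqref{eq:iso} with $\tau=\frac1{4\pi}\log T$.

For the supremum, put $\ell=\sqrt T$ and write $\beta=\beta*\theta_\ell+\Delta\psi$ with $\psi$ stationary. The fields $\beta*\theta_\ell$ and $\psi$ have standard deviations $\mathcal O(\ell^{-1})$ and $\mathcal O(\ell)$, and their gradients obey the same bounds. Moreover
\[
\int G\beta\le T\sup_{\DD_R}|\beta*\theta_\ell|+2\sup_{\DD_R}|\psi| .
\]
Dudley's entropy bound gives the second estimate.

For a disc of radius $r$ we have $T=r^2/4$, $\int G^2=T/2\pi$ and $\widehat G=(1-J_0(r|k|))|k|^{-2}$. The last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:off}]
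Since $b_+\ge b$, it suffices to show $\log\nu_b(e^{-t})\sim-I(t)$.

\emph{Upper bound.} Fix a small $b_0>0$. Put $b_1=b-b_0$, $R=t^2$ and $v=\Psi+b_0|z|^2/4$, so that $\Delta v=\beta-b_1$. Let $v^*$ be the least superharmonic majorant of $v$ on $\DD_R$, and let $w=v^*-v\ge0$. This solution of the obstacle problem is continuous, vanishes on $\partial\DD_R$, and satisfies $-\Delta w=\beta-b_1$ where $w>0$.

Let $\mathcal E$ be the event $\max w\le t$. If it fails, Green's formula on a smooth set $\{w>\tau\}$, with $\tau>0$ small, produces $G$ with $\int G(\beta-b_1)>t$. Sort these $G$ by $T=\lceil\int G\rceil\le R^2$. We have $\sqrt{T\log R}=o(t+b_1T)$ uniformly in $T$. So Lemma \ref{l:green} and the Borell--TIS inequality give
\[
\PP(\mathcal E^c)\le\sum_{T=1}^{\lceil R^2\rceil}\exp\Big(-\frac{(1-o(1))(t+b_1T)^2}{2(1+\varepsilon)\sigma^2(T)+2C_\varepsilon}\Big).
\]
Minimising the exponent over $T$ shows that, for every $\varepsilon'>0$, we can choose $b_0$ and $\varepsilon$ so that $\PP(\mathcal E^c)\le e^{-(1-\varepsilon')I(t)}$ for large $t$.

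On $\mathcal E$, let $\tilde v$ be a smooth superharmonic function on $\DD_{R-1}$ with $|\tilde v-v^*|\le1$. Put
\[
\Psi_1=\tilde v-\tfrac{b_0}4|z|^2+\tfrac{b_0}4\langle z\rangle .
\]
Then $\Delta\Psi_1\le-b_0/2$. By \eqref{eq:a},
\[
4\|e^{-\Psi_1}\partial_{\bar z}f\|^2\ge b_0\|e^{-\Psi_1}f\|^2,\qquad f\in C_c^\infty(\DD_{R-1}).
\]
Also $-1\le\Psi_1-\Psi-\frac{b_0}4\langle z\rangle\le t+1$. Take $f=\chi e^\Psi u$, with a cutoff $\chi$ equal to $1$ on $\DD_{R/2}$. This gives
\[
\|u\|_{L^2(\DD_1)}\le Ce^t\big(\|au\|_{L^2(\DD_R)}+e^{-b_0R/8}\|u\|_{L^2(\DD_R)}\big).
\]

Let $E=e^{-(1+\varepsilon)t}$. Square, sum over an orthonormal basis of the range of $\Pi$, and use Lemma \ref{l:dens}(1). We get $\EE\,\one_{\mathcal E}\int_{\DD_1}\varrho=o(1)\,\nu_b(E)$. By Lemma \ref{l:dens}(2) and H\"older's inequality,
\[
\nu_b(E)\le\EE\,\one_{\mathcal E^c}\int_{\DD_1}\varrho\le C_p\,\PP(\mathcal E^c)^{1-1/p}\qquad\text{for every }p<\infty.
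\]
This proves the upper bound, locally uniformly in $b>0$.

\emph{Lower bound.} Let $T=t/\log t$ in case (A) and $T=t/b$ in case (B), and put $r=2\sqrt T$. Choose the gauge with $\Psi=0$ on $\partial\DD_r$. Then $\Psi(0)=bT-\int G\beta$, with $G$ the Green function of $\DD_r$. By Lemma \ref{l:green},
\[
\PP(\Psi(0)\le-t)=e^{-(1+o(1))I(t)}.
\]
Outside an event of probability $\mathcal O(e^{-ct^4})$ we have $|B|\le t^2$ on $\DD_r$, and then $|\nabla\Psi|\le t^3$. Take $u=\chi e^{-\Psi}$, where $\chi$ drops from $1$ to $0$ within distance $t^{-3}$ of $\partial\DD_r$. Then $\|au\|\le t^Ce^{-t}\|u\|$, and Lemma \ref{l:dens}(4) finishes the proof.
\end{proof}

\section{Random vector potentials at the critical flux}\label{s:A}

\begin{theo}[Power law and freezing]\label{t:A}
Assume \textup{(A)} and $b=0$, and let $\zz$ be given by \eqref{eq:z}. Then
\[
\lim_{E\downarrow0}\frac{\log N(E)}{\log E}=\frac2\zz .
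\]
If $g<2\pi$, then $cE^{2/\zz}\le N(E)\le CE^{2/\zz}$ for some $c,C>0$ and all small $E$.
\end{theo}

If $m\ge1$, then $b_+>0$ and $\nu_{b_+}$ is negligible by the proof of Theorem \ref{t:off}. So we only need to estimate $\nu_0$.

\subsection{Partition functions}
Let $\Psi$ be the Gaussian solution of $\Delta\Psi=\beta$ with stationary increments and spectral density $s(k)/|k|^2$. Put $\gamma=\sqrt{2g/\pi}$ and $X=2\Psi/\gamma$. Then
\[
\EE|X(z)-X(z')|^2=2\log(1+|z-z'|)+\mathcal O(1).
\]
Also $\zz=1+\gamma^2/2$ for $\gamma\le2$, and $\zz=2\gamma-1$ for $\gamma\ge2$.

At scale $L\ge1$ we add a constant to $\Psi$ so that $X*\theta_L(0)=0$. For each fixed $K$, we then have
\begin{equation}\label{eq:cov}
\EE X(z)X(z')=\log\frac L{1+|z-z'|}+\mathcal O(1),\qquad z,z'\in\DD_{KL}.
\end{equation}
Define
\[
Z_\pm(\Omega)=\int_\Omega e^{\pm2\Psi},\qquad Y(L)=L^{-1}\big(Z_+(\DD_L)Z_-(\DD_L)\big)^{1/2}.
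\]
The quantity $Y$ does not depend on the additive constant. In this section $\varepsilon=0$ if $\gamma<2$, while $\varepsilon>0$ is arbitrarily small if $\gamma\ge2$. We put $\zeta=\zz+\varepsilon$.

\begin{lemm}\label{l:Z}
\begin{enumerate}
\item For some $p>2/\zeta$ and all $L\ge1$, $\EE Y(L)^p\le CL^{p\zeta}$.
\item For each disc $\Omega$ and $\delta>0$, there is $c>0$ such that for large $L$
\[
\PP\big(Z_\pm(L\Omega)\ge cL^{\zz+1-\varepsilon}\big)\ge1-\delta .
\]
\end{enumerate}
\end{lemm}
\begin{proof}
(1) For $\gamma<2$, take $p=2$. Since $\EE e^{\gamma(X(z)-X(z'))}\le C(1+|z-z'|)^{\gamma^2}$, we get $\EE Y^2\le CL^{2+\gamma^2}$.

For $\gamma\ge2$, take $p=2/\gamma\le1$, so that $p\zz>2$. The oscillation of $X$ on a unit square has Gaussian tails. Summing over the unit squares $Q$ that meet $\DD_L$, and using H\"older's inequality and \eqref{eq:cov},
\[
\EE Z_\pm(\DD_L)^p\le\sum_Q\EE\sup_Qe^{\pm2X}\le CL^{4+p\varepsilon}.
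\]
Now apply Cauchy--Schwarz and note that $4/p-1=\zz$.

(2) We use the following standard fact. Let $0<\gamma<2$, and let $X_h$ be continuous centred Gaussian fields on $\Omega$ with covariance $-\log(|y-y'|+h)+\mathcal O(1)$. Then $h^{\gamma^2/2}\int_\Omega e^{\gamma X_h}$ is tight in $(0,\infty)$ as $h\to0$. This is Kahane's theorem that subcritical multiplicative chaos is almost surely positive, transferred between covariances by his convexity inequality for $x\mapsto e^{-\lambda x}$; see \cite{Ka85} and \cite[\S2]{RV14}. By \eqref{eq:cov}, it proves (2) for $\gamma<2$.

For $\gamma\ge2$, the function $F(\gamma')=\log\int_{L\Omega}e^{\pm\gamma'X}$ is convex. For $\gamma_1<\gamma_2<2$ we know that $F(\gamma_j)/\log L\to2+\gamma_j^2/2$ in probability. Extrapolate linearly to $\gamma$ and take $\gamma_1$ close to $2$. This gives $F(\gamma)\ge(2\gamma-\varepsilon)\log L$ with probability tending to one.
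\end{proof}

\subsection{The upper bound}
For compactly supported $u$, Cauchy's formula gives
\[
u=K(au),\qquad K(z,z')=\frac i{2\pi}\,\frac{e^{\Psi(z')-\Psi(z)}}{z-z'} .
\]
Restrict $K$ to a large dyadic square $Q_*$. We claim that $K=K_1+K_2$ with
\begin{equation}\label{eq:K}
\|K_1\|\le\frac1{4E},\qquad\EE\rank K_2\le C|Q_*|E^{2/\zeta}.
\end{equation}

We use the decomposition of the fast multipole method \cite{GR87}. Call two dyadic squares of equal size adjacent if their closures meet. Then $K$ is a sum of blocks $\one_QK\one_{Q'}$ of two kinds. \emph{Near} blocks have $Q,Q'$ adjacent of side $1$. \emph{Far} blocks of level $j\ge0$ have $Q,Q'$ of side $2^j$, not adjacent, but with adjacent parents. On each level, every square occurs in a bounded number of blocks.

In a far block, expand $(z-z')^{-1}$ in powers of $z-z_Q$, where $z_Q$ is the centre of $Q$. The series converges with ratio at most $\sqrt2/3<1/2$. Its first $r$ terms have rank at most $r$. The remainder has norm at most $C2^{-r}Y_Q$, where $Y_Q$ has the law of $Y(8\cdot2^j)$. So the block is within $\tau$ of an operator of rank
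\[
\max\big(0,\lceil\log_2(CY_Q/\tau)\rceil\big)\le C_q(Y_Q/\tau)^q\qquad\text{for every }q>0 .
\]

Define $J$ by $2^{J\zeta}=1/E$. Fix $\delta>0$ with $p(\zeta-\delta)>2$, and $q\in(0,p)$ with $q(\zeta+\delta)<2$. On level $j$, use the tolerance $\tau_j=cE^{-1}2^{-\delta|j-J|}$. For small $c$, the sum of all errors has norm at most $1/(8E)$. By Lemma \ref{l:Z}(1), the expected rank per unit area is at most
\[
C\sum_{j\le J}4^{-j}2^{p(\zeta-\delta)(j-J)}+C\sum_{j>J}4^{-j}2^{q(\zeta+\delta)(j-J)}\le C4^{-J}=CE^{2/\zeta}.
\]

The Cauchy transform of a bounded set lies in the Schatten class $\mathcal S_4$. So a near block has at most $CE^4\exp(4\osc_{3Q}\Psi)$ singular values above $c/E$. The expectation of this number is $\mathcal O(E^4)$. This proves \eqref{eq:K}.

Let $0\le\chi\le1$ be a fixed bump function dilated to fit $Q_*$, so that $\int|\nabla\chi|^2=\mathcal O(1)$. Split $\chi\Pi=K(a\chi\Pi)$ along the range of $K_2$ and its orthogonal complement:
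\[
\|\chi\Pi\|_\HS^2\le\rank K_2+\frac1{16E^2}\|a\chi\Pi\|^2_\HS .
\]
By Lemma \ref{l:dens}(1),
\[
\tfrac78\,\nu_0(E)\int\chi^2\le C|Q_*|E^{2/\zeta}+CE^{-2}\nu_0(E).
\]
Letting $|Q_*|\to\infty$ gives $\nu_0(E)\le CE^{2/\zeta}$.

\subsection{The lower bound}
Fix an integer $k>\zeta+3$. Let $\Omega_0,\dots,\Omega_k$ be disjoint discs of small radius centred at the $(k+1)$-th roots of unity. Define probability densities
\[
h_j=e^{2\Psi}\one_{L\Omega_j}/Z_+(L\Omega_j).
\]
The matrix $\int(z/L)^nh_j$, $0\le n,j\le k$, is a small perturbation of a Vandermonde matrix. So there are $c_j=\mathcal O(1)$ such that $h=\sum c_jh_j$ satisfies $\int(z/L)^nh=\delta_{nk}$ for $0\le n\le k$. Set
\[
f(z)=\int\frac{h(z')}{z-z'}\,dz',\qquad u=e^{-\Psi}f .
\]
There is a deterministic $R_0$ such that $|f(z)|$ is comparable to $L^k|z|^{-k-1}$ for $|z|\ge R_0L$. Fix a disc $\Omega_*\subset\DD_{2R_0}\setminus\DD_{R_0}$.

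By Lemma \ref{l:Z} and Markov's inequality, the following hold together with probability at least $1/2$:
\[
Z_+(L\Omega_j),\ Z_-(L\Omega_*)\ge cL^{\zz+1-\varepsilon},\qquad Y(2^nL)\le C2^n(2^nL)^\zeta\quad\text{for all }n\ge1 .
\]
On this event,
\[
\|au\|^2=4\pi^2\sum_j\frac{|c_j|^2}{Z_+(L\Omega_j)}\le CL^{-\zz-1+\varepsilon},\qquad \|u\|^2\ge cL^{-2}Z_-(L\Omega_*)\ge cL^{\zz-1-\varepsilon}.
\]
Moreover
\[
Z_-(\DD_{2^nL})\le\frac{(2^nL)^2\,Y(2^nL)^2}{Z_+(L\Omega_0)}\le C2^{(4+2\zeta)n}L^{\zz+1+3\varepsilon}.
\]
Let $\chi=(1+|z|/L)^{-2}$. Summing over dyadic annuli and using $k>\zeta+3$, we find $u\in L^2$ and $\|u/\chi\|^2\le CL^{4\varepsilon}\|u\|^2$.

For $E=CL^{-\zz+\varepsilon}$ with $C$ large, $\|au\|\le\frac12E\|u\|$. Hence
\[
\tfrac34\|u\|^2\le\|\Pi u\|^2\le\|\chi\Pi\|_\HS^2\,\|u/\chi\|^2 .
\]
So $\|\chi\Pi\|_\HS^2\ge cL^{-4\varepsilon}$ with probability at least $1/2$. Since $\int\chi^2=CL^2$, Lemma \ref{l:dens}(1) gives $\nu_0(E)\ge cL^{-2-4\varepsilon}$. This completes the proof of Theorem \ref{t:A}.\qed

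\section{Short-range magnetic fields at the critical flux}\label{s:B}

\begin{theo}[Dyson singularity]\label{t:B}
Assume \textup{(B)}. Let $\mathfrak m=2$ if $m=0$, and $\mathfrak m=1$ if $m\ge1$. If $b=0$, then
\[
N(E)\sim\frac{\mathfrak m\,g}{8\pi^2|\log E|},\qquad E\downarrow0 .
\]
If instead the flux varies with $E$ so that $b=\kappa/|\log E|$ for a fixed $\kappa>0$, then
\[
N(E)\sim\frac{\mathfrak m\,b}{2\pi}\,\frac1{e^{4\pi\kappa/g}-1}.
\]
\end{theo}

\begin{rem}
For large $\kappa$, the second formula has the same exponent $E^{4\pi b/g}$ as Theorem \ref{t:off}. The two proofs obtain the constant $4\pi$ independently: there from the isoperimetric inequality, here from dimensional reduction.
\end{rem}

Fix $\kappa\ge0$. Put $\lambda=4\pi\kappa/g$ and $\Lambda=\frac g{4\pi}\frac\lambda{e^\lambda-1}$, with $\Lambda=\frac g{4\pi}$ for $\kappa=0$. We shall prove that, for $b=\kappa/t$ and every small $\varepsilon>0$,
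\begin{equation}\label{eq:goal}
\limsup_{t\to\infty}\,t\,\nu_b(e^{-(1+21\varepsilon)t})\le\frac\Lambda{2\pi},\qquad
\liminf_{t\to\infty}\,t\,\nu_b(e^{-(1-6\varepsilon)t})\ge\frac\Lambda{2\pi(1+\varepsilon)^2}.
\end{equation}
Since $\Lambda$ is continuous in $\kappa$, this and Proposition \ref{p:red} imply the theorem. Indeed, $b_+=b$ if $m=0$, and otherwise $\nu_{b_+}$ is negligible by Section \ref{s:off}.

\subsection{Dimensional reduction}
We use the following result, which is the convex case of \cite{ADG20} after a change of scale.

\begin{prop}\label{p:PS}
Let $V\in C^\infty(\RR)$ satisfy $0<c\le V''\le C$, and let $\xi$ be white noise on $\RR^2$. Then
\[
\Delta W=V'(W)+\sqrt g\,\xi
\]
has a continuous solution that is a translation covariant function of $\xi$. The law of $W(0)$ has density proportional to $e^{-4\pi V/g}$.
\end{prop}

Subtract from $W$ the Gaussian field $-\sqrt g(1-\Delta)^{-1}\xi$ and use interior elliptic estimates. This shows that $W$ is locally H\"older continuous and that $\sup_{\DD_1}|W|$ has all moments. By Borel--Cantelli, $W(y)=o(|y|)$ almost surely.

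Let $\Theta\ge0$ be smooth and convex, zero exactly on $[0,1]$, and quadratic near $\pm\infty$. For small $\eta>0$, set
\[
V_0(w)=\tfrac\eta2(w-1)^2+\eta^{-1}\Theta(w),\qquad V(w)=V_0(w)-\kappa w .
\]
Let $W$ be the solution driven by the white noise $\xi_t(y)=t\,\xi(ty)$. Its law does not depend on $t$. Define
\[
B_0=-V_0'(W)=-\kappa-V'(W).
\]
Then $B_0>0$ exactly where $W<1$, and $B_0\ge\eta\varepsilon$ where $W\le1-\varepsilon$.

As $\eta\to0$, the density $p_\eta$ of $W(0)$ tends to the probability density on $[0,1]$ proportional to $e^{\lambda w}$, and its moments stay bounded. Integrating by parts, for each $c\in[0,1]$,
\begin{equation}\label{eq:Lam}
\EE\big[B_0\one_{W<c}\big]=\frac g{4\pi}\big(p_\eta(c)-\lambda\,\PP(W<c)\big)\longrightarrow\Lambda\qquad(\eta\to0).
\end{equation}

Let $\psi$ be the stationary continuous Gaussian field with $\Delta\psi=\beta-\sqrt g\,\xi$. It exists because $\sqrt s=\sqrt g+\mathcal O(|k|^2)$. Then
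\begin{equation}\label{eq:dec}
B=\Delta\big(tW(\cdot/t)+\psi\big)+t^{-1}B_0(\cdot/t).
\end{equation}
So conjugation by a weight of oscillation about $t$ replaces $B$ by a slowly varying field. The two bounds in \eqref{eq:goal} count the states in the lowest Landau level of that field.

\subsection{The upper bound}
\emph{Step 1: a bounded weight.} Let $0<\delta\le\varepsilon$ and $\ell=\delta t$. Let $r$ run over the numbers $2^{-j}\ell\ge1$, $j\ge0$. Telescoping gives
\[
\beta=\sqrt g\,\xi*\theta_\ell+\sum_r\Delta\psi_r .
\]
Here $\Delta\psi_r=\sqrt g\,\xi*(\theta_{r/2}-\theta_r)$, except that $\Delta\psi_r=\beta-\sqrt g\,\xi*\theta_r$ for the smallest $r$. Each $\psi_r$ is a smooth stationary Gaussian field, and $\partial^\alpha\psi_r$ has standard deviation $\mathcal O(r^{1-|\alpha|})$.

Fix a smooth $F:\RR\to[-2,2]$ with bounded derivatives and $F(x)=x$ on $[-1,1]$. Put
\[
A_r=\varepsilon t\sqrt{r/\ell}\ge r,\qquad\tilde\psi_r=A_rF(\psi_r/A_r).
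\]
The field $e_r=\Delta(\psi_r-\tilde\psi_r)$ vanishes unless $|\psi_r|>A_r$, and $A_r^2/r^2=(\varepsilon/\delta)^2\ell/r$. H\"older's inequality gives
\[
t\sum_r\|e_r\|_2\le C\sum_r\frac tr\,e^{-c(\varepsilon/\delta)^2\ell/r}\le C\delta^{-1}e^{-c\varepsilon^2/\delta^2}.
\]

Similarly, let $W_\delta=W*\theta_\delta$ and $\widetilde W=F_\varepsilon(W_\delta)$. Here $F_\varepsilon$ is smooth with bounded derivatives, is the identity on $[-\varepsilon,1+\varepsilon]$, and takes values in $[-2\varepsilon,1+2\varepsilon]$. The moments of the derivatives of $W_\delta$ are bounded uniformly in $\eta$. By Jensen's inequality, $\PP(W_\delta\notin[-\varepsilon,1+\varepsilon])\to0$ as $\eta\to0$. Hence $e'=\Delta(W_\delta-\widetilde W)$ satisfies $\|e'\|_2\to0$.

Put $w=t\widetilde W(\cdot/t)+\sum_r\tilde\psi_r$. Then $\osc w\le(1+20\varepsilon)t$ for every realisation, and
\[
B_1:=B-\Delta w=t^{-1}\big(B_\delta(\cdot/t)+e\big),\qquad B_\delta=B_0*\theta_\delta,\quad e=e'(\cdot/t)+t\sum_re_r .
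\]
Taking first $\delta$ and then $\eta$ small, we arrange that $\|e\|_2\le\delta^6$. Since $B_\delta=-\kappa-\Delta W_\delta+\sqrt g\,\xi_t*\theta_\delta$, we also have $\|B_\delta\|_2\le C\delta^{-2}$, uniformly in $\eta$.

Let $a_1=e^wae^{-w}$, which is the operator for the field $B_1$. Let $\Pi$, $\varrho$ and $\nu$ refer to $a_1$ at energy $E_1=e^{-\varepsilon t}$. By Lemma \ref{l:sim},
\[
\nu_b(e^{-(1+21\varepsilon)t})\le\nu<\infty .
\]
By Lemma \ref{l:dens}(3), $\|\varrho\|_2\le C\delta^{-2}/t$.

\emph{Step 2: a local Morse inequality.} We argue as in \cite{Be04}. Let $R=\sqrt t/\delta$. Let $\mathcal E$ be the event that
\begin{itemize}
\item the mean of $e^2$ over $\DD_R$ is at most $\delta^6$,
\item $|B_\delta(z/t)-B_\delta(0)|\le\delta^3$ on $\DD_R$, and
\item $|B_\delta(0)|\le\sqrt t$.
\end{itemize}
Then $\PP(\mathcal E^c)\le\delta^6+o(1)$ as $t\to\infty$. By Cauchy--Schwarz,
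\begin{equation}\label{eq:bad}
t\,\EE\,\one_{\mathcal E^c}\int_{\DD_1}\varrho\le C\delta+o(1).
\end{equation}

The Green function of $\DD_R$ has $L^2$ norm $\mathcal O(R)$. So on $\mathcal E$ we may choose the gauge on $\DD_R$ in which the potential of $B_1$ is
\[
\Psi_1=\tfrac14b_*|z|^2+\mathcal O(\delta),\qquad b_*=B_\delta(0)/t .
\]
Let $P$ be the orthogonal projection of $L^2(\DD_R)$ onto the functions $e^{-\Psi_1}f$ with $f$ holomorphic. For $z\in\DD_1$, the mean value property on the disc of radius $R-1$ about $z$ gives
\[
P(z,z)\le e^{C\delta}\Big(\int_{\DD_{R-1}}e^{-b_*|z'|^2/2}dz'\Big)^{-1}\le e^{C\delta}\Big(\frac{(b_*)_+}{2\pi}+\frac1{\pi(R-1)^2}\Big).
\]
Since $\osc_{\DD_R}\Psi_1\le C_\delta\sqrt t$, the Cauchy transform shows that
\[
\|(1-P)u\|_{L^2(\DD_R)}\le e^{C_\delta\sqrt t}\|a_1u\|_{L^2(\DD_R)} .
\]
Therefore, on $\mathcal E$,
\[
\|\one_{\DD_1}\Pi\|_\HS\le\|\one_{\DD_1}P\|_\HS+e^{C_\delta\sqrt t}\|\one_{\DD_R}a_1\Pi\|_\HS .
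\]
By Lemma \ref{l:dens}(1), the last term is exponentially small in $L^2(\PP)$. Combine this with \eqref{eq:bad} and $\EE(B_\delta)_+\le\EE(B_0)_+$ to get
\[
\limsup_{t\to\infty}t\nu\le\frac{e^{C\delta}}{2\pi}\,\EE(B_0)_++C\delta .
\]
Let $\eta\to0$, using \eqref{eq:Lam} with $c=1$, and then let $\delta\to0$. This proves the first half of \eqref{eq:goal}.

\subsection{The lower bound}
We begin with a deterministic construction.

\begin{lemm}\label{l:quasi}
Let $\varphi=\varphi_0+W$ on $\CC$, with $W$ continuous and $\Delta\varphi_0$ locally H\"older continuous. Assume that $O=\{W<1-\varepsilon\}$ is bounded and $\inf_O\Delta\varphi_0>0$. Let $d_t$ be the largest dimension of a subspace of $C_c^\infty(O)$ on which
\[
\|e^{-t\varphi}\partial_{\bar y}f\|\le e^{-(1-3\varepsilon)t}\|e^{-t\varphi}f\| .
\]
Then $\liminf_{t\to\infty}d_t/t\ge\frac1{2\pi}\int_{\{W<0\}}\Delta\varphi_0$.
\end{lemm}
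\begin{proof}
Let $\delta>0$ be small. Choose finitely many disjoint closed discs in $\{W<0\}$, with centres $y_j$ and radii $r_j$, that cover this set up to measure $\delta$ and on each of which $\Delta\varphi_0$ varies by less than $\delta$. Add to $\varphi_0$ the Newton potential of a H\"older continuous function of size $\mathcal O(\delta)$ supported in $O$. In this way we obtain $\varphi_1\in C^2$ such that $\varphi_1=\varphi_0+\mathcal O(\delta)$ on $O$, $\inf_O\Delta\varphi_1>0$, and $\Delta\varphi_1$ is a constant $b_j$ on the $j$-th disc. On that disc,
\[
\varphi_1=\operatorname{Re}F_j+\tfrac14b_j|y-y_j|^2\qquad\text{with $F_j$ holomorphic.}
\]

Let $\chi_j$ be a radial cutoff in the $j$-th disc, equal to $1$ up to radius $(1-\delta/4)r_j$. Consider the functions
\[
\chi_je^{tF_j}(y-y_j)^n,\qquad0\le n\le\tfrac12(1-\delta)\,t\,b_jr_j^2 .
\]
They are orthogonal for the norm $\|e^{-t\varphi_1}\cdot\|$, and so are their $\partial_{\bar y}$-derivatives. The density $|y|^{2n}e^{-tb_j|y|^2/2}$ peaks at a radius at most $\sqrt{1-\delta}\,r_j$. So on their span,
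\[
\|e^{-t\varphi_1}\partial_{\bar y}f\|\le e^{-ct}\|e^{-t\varphi_1}f\| .
\]
The span has dimension at least $\frac t{2\pi}\big(\int_{\{W<0\}}\Delta\varphi_0-C\delta\big)$.

H\"ormander's $L^2$ estimate \cite{Ho65} holds on every open subset of $\CC$. It shows that the minimal solution of $\partial_{\bar y}v=\partial_{\bar y}f$ in $O$ satisfies
\[
\|e^{-t\varphi_1}v\|_{L^2(O)}\le Ct^{-1/2}\|e^{-t\varphi_1}\partial_{\bar y}f\|\le\tfrac12\|e^{-t\varphi_1}f\|
\]
for large $t$. Let $\chi\in C_c^\infty(O)$ equal $1$ on $\{W\le1-2\varepsilon\}$, and put $\tilde f=\chi(f-v)$. Then $\partial_{\bar y}\tilde f$ is supported where $W\ge1-2\varepsilon$, while $f$ is supported where $W<0$. Hence
\[
\|e^{-t\varphi}\partial_{\bar y}\tilde f\|\le Ce^{-(1-2\varepsilon-C\delta)t}\|e^{-t\varphi_1}f\|,\qquad
\|e^{-t\varphi}\tilde f\|\ge\tfrac12e^{-C\delta t}\|e^{-t\varphi_1}f\| .
\]
The map $f\mapsto\tilde f$ is linear and injective. Letting $\delta\to0$ proves the lemma.
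\end{proof}

By \eqref{eq:dec}, we can write $\Psi(z)=t(\varphi_0+W)(z/t)+\psi(z)$ with $\Delta\varphi_0=B_0$. For large $L$, choose a smooth radial $q\ge0$ such that
\[
q=0\text{ on }\DD_L,\qquad\Delta q\le\eta\varepsilon/2,\qquad q(y)\ge c(|y|-L-1)_+^2,
\]
with $c>0$ independent of $L$. Let $\mathcal E_L$ be the event that $\{W+q<1-\varepsilon\}\subset\DD_{(1+\varepsilon)L}$. Since $W(y)=o(|y|)$, we have $\PP(\mathcal E_L)\to1$ as $L\to\infty$. On $\mathcal E_L$, Lemma \ref{l:quasi} applies to the pair $\varphi_0-q$, $W+q$. The law of the resulting $d_t$ is determined by that of $W$.

With probability tending to one as $t\to\infty$, $|\psi|\le\varepsilon t$ on $\DD_{2Lt}$. Then the functions $u=e^{-\Psi}f(\cdot/t)$, with $f$ as in the lemma, are supported in $\DD_{(1+\varepsilon)Lt}$ and satisfy $\|au\|\le e^{-(1-5\varepsilon)t}\|u\|$. Lemma \ref{l:dens}(4) and Fatou's lemma, applied to truncations of $d_t/t$, give
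\[
\pi(1+\varepsilon)^2L^2\,\liminf_{t\to\infty}t\,\nu_b(e^{-(1-6\varepsilon)t})\ge\frac1{2\pi}\,\EE\Big[\one_{\mathcal E_L}\int_{\DD_L}B_0\one_{W<0}\Big].
\]
Divide by $\pi L^2$ and let $L\to\infty$. Since $\|B_0\|_2<\infty$, the right side tends to $\frac1{2\pi}\EE[B_0\one_{W<0}]$. Finally let $\eta\to0$ and use \eqref{eq:Lam} with $c=0$. This proves the second half of \eqref{eq:goal}, and with it Theorem \ref{t:B}.\qed

\end{document}
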